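\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RR}{\mathbb R}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Sing}{\mathcal S}

\title{Ricci pinching and compactness of ancient Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that a noncollapsed ancient Ricci flow with pinched Ricci curvature is compact or Ricci flat. Thus the Hamilton--Ni pinching conjecture, which fails for individual metrics from dimension four on, holds for these flows in every dimension. This settles the case left open by a dichotomy of Deng, Wang and Zhang. We also show that a closed Ricci flow that stays positively pinched shrinks to a point, with scalar curvature comparable to $(T-t)^{-1}$ everywhere. The main tool is a Harnack inequality for the scalar curvature of noncollapsed flows with nonnegative Ricci curvature.
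\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Pointwise pinching of the curvature tends to force a complete manifold to close up. For the Ricci tensor, this is now known to be true in dimension three and false in higher dimensions. Here we ask whether it remains true for ancient Ricci flows, which are the objects that arise in singularity analysis. We give an affirmative answer for noncollapsed flows of any dimension.

A Riemannian metric $g$ with scalar curvature $R$ is \emph{$\varepsilon$-pinched}, where $\varepsilon>0$, if
\[
\Ric\ge\varepsilon Rg\ge0 .
\]
A Ricci flow $(M^n,g(t))$ is $\varepsilon$-pinched if every time slice is. All our flows are connected and complete, and have bounded curvature on each compact time interval. No estimate depends on the size of this bound. An ancient flow is \emph{noncollapsed} if $\mu(g(t),\tau)\ge-Y$ for some $Y$, all $t$ and all $\tau>0$, where
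\[
\mu(g,\tau)=\inf_{\|w\|_{L^2}=1}\int_M\left[\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2\right]dv-\frac n2\log(4\pi\tau)-n
\]
is Perelman's entropy. This condition is equivalent to a bound on the Nash entropy \cite{CMZ}, and it is inherited by blow-up limits of closed flows \cite{Perelman}.

Hamilton conjectured that a complete pinched three-manifold is compact or flat \cite[Conjecture 3.39]{CLN}. This was proved through the work of Lott \cite{Lott}, Deruelle, Schulze and Simon \cite{DSS1}, and Lee and Topping \cite{LT}. Ni \cite{Ni05,Ni25} asked whether a complete pinched manifold of any dimension is compact or Ricci flat. Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST} obtained compactness or flatness under the stronger PIC1 pinching. Deng and Ji \cite{DJ} settled the K\"ahler case; see also \cite{DZ,LN}. In general the answer is negative: Yin \cite{Yin} constructed complete noncompact pinched metrics with $\Ric>0$ in every dimension $n\ge4$.

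For flows, Deruelle, Schulze and Simon \cite{DSS2} proved that a pinched immortal solution with Euclidean volume growth, $|\Rm|\le C/t$ and $|\Rm|\le CR$ is flat. The question for ancient solutions was taken up by Deng, Wang and Zhang \cite{DWZ}. They showed that a noncollapsed pinched ancient flow is compact unless all its tangent flows at infinity are Ricci-flat cones. This leaves open whether there is a noncompact example with positive Ricci curvature. Our first theorem rules it out.

\begin{theorem}\label{thm:main}
Let $(M^n,g(t))_{t\le0}$ be a noncollapsed ancient Ricci flow satisfying
\[
\Ric\ge\varepsilon Rg\ge0
\]
for some $\varepsilon>0$. Then either $M$ is compact, or $g(t)$ is a static Ricci-flat metric.
\end{theorem}

Pinching cannot be weakened to $\Ric>0$, because of the Bryant soliton. Ricci flatness cannot be improved to flatness, because of the Eguchi--Hanson metric. We do not treat collapsed flows, for which the statement fails in dimension two on the cigar soliton.

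Theorem~\ref{thm:main} comes from an a priori estimate. Estimates of this type were proved by Perelman \cite[\S11]{Perelman} for nonnegative curvature operator, and by Simon and Topping \cite{ST} for a lower Ricci bound in dimension three. In both settings the scalar curvature controls the full curvature tensor. There is no such control here.

\begin{theorem}\label{thm:estimate}
Let $(M^n,g(t))_{t\in[0,T]}$ be an $\varepsilon$-pinched Ricci flow. Suppose that $\theta,r_0>0$ and
\[
\Vol_tB_t(x,r_0)\ge\theta\omega_nr_0^n\qquad\text{for all }(x,t),
\]
where $\omega_n$ is the volume of the Euclidean unit ball. Then
\[
R\le C(n,\varepsilon,\theta)\left(\frac1t+\frac1{r_0^2}\right)\qquad\text{on }M\times(0,T].
\]
\end{theorem}

On closed manifolds this extends part of Hamilton's theorem on three-manifolds \cite{Hamilton} to all dimensions. Pinching is preserved when $n=3$, but must be assumed along the flow when $n\ge4$.

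\begin{corollary}\label{cor:closed}
Let $(M^n,g(t))_{t\in[0,T)}$ be a maximal Ricci flow on a closed manifold, with $\Ric\ge\varepsilon Rg>0$ at all times. Then there is a constant $C$ such that, on $M\times[0,T)$,
\[
C^{-1}\le(T-t)R\le C,\qquad C^{-1}\le\frac{\diam(M,g(t))}{\sqrt{T-t}}\le C .
\]
\end{corollary}

The central step needs no pinching. It says that small scalar curvature at a single point controls the scalar curvature at earlier times, even near points where the flow is close to a singular space.

\begin{theorem}\label{thm:harnack}
Given $n$ and $\theta>0$, there are $q_0,C>0$ with the following property. Let $(M^n,g(t))_{|t|\le r^2}$ be a Ricci flow with $\Ric\ge0$ and $\Vol_tB_t(y,r)\ge\theta\omega_nr^n$ for all $(y,t)$. If
\[
m:=\inf_{B_{r^2}(x,r)}R(\cdot,r^2)\le q_0r^{-2},
\]
then $R\le Cm$ on $B_0(x,r)\times[-r^2/4,r^2/4]$.
\end{theorem}

Our plan has parallels with the proof by Ou and Wu \cite{OW} that a noncompact shrinker with $R\ge(n-1)/2$ is a quotient of a cylinder. They use the radial part of the Bianchi identity to show that the scalar curvature excess is a supersolution. Unless the excess vanishes, a barrier bounds it from below, and this conflicts with the monotonicity of a volume ratio at the critical growth rate.

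We apply three analogous ingredients to $R$ itself. A barrier shows that $R$ decays at most polynomially as one moves out from a point of large curvature. Monotonicity of the volume ratio, at a critical density, then produces a Ricci-flat cone $\RR^k\times C(Z)$ carrying a nonzero limit $h\ge0$ of normalized Ricci tensors. There is no soliton potential, and the distance to $\RR^k$ takes its place. The trace of $h$ decays at infinity, so it must have a heat source on $\RR^k$. The radial part of the Bianchi identity forbids such a source in codimension at least three. This proves Theorem~\ref{thm:harnack}. Pinching then supplies its smallness hypothesis wherever a time slice looks like a cone or contains a line.

Section~\ref{sec:prelim} collects the results on Ricci limit spaces and Ricci flow that we need. The barrier is constructed in Section~\ref{sec:barrier}, and the Liouville theorem for $h$ is proved in Section~\ref{sec:liouville}. These are combined in Section~\ref{sec:critical} to give Theorem~\ref{thm:harnack}. Section~\ref{sec:pinching} treats pinched flows and contains the remaining proofs.

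\section{Preliminaries}\label{sec:prelim}
We write $d_t$, $B_t$, $\Vol_t$ and $dv_t$ for the distance, balls, volume and measure of $g(t)$, and put
\[
\Theta(x,t,r)=\frac{\Vol_tB_t(x,r)}{\omega_nr^n},\qquad P(x,t,r)=B_t(x,r)\times[t-r^2,t+r^2].
\]
Fix $\theta>0$. A flow is \emph{admissible at scale $r_0$} if $\Ric\ge0$ and $\Theta(x,t,r_0)\ge\theta$ for all $(x,t)$. By the Bishop--Gromov inequality it is then admissible at all smaller scales. Constants $c,C>0$ depend only on $n$, $\theta$ and any displayed arguments.

Along a Ricci flow, $\partial_tdv=-R\,dv$ and
\begin{equation}\label{eq:identities}
\partial_t\Ric=\Delta_L\Ric,\qquad \dv\Ric=\tfrac12dR,\qquad(\partial_t-\Delta)R=2|\Ric|^2,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian. If $\Ric\ge0$, then distances do not increase, $|\Ric|\le R$, and
\begin{equation}\label{eq:Rineq}
0\le(\partial_t-\Delta)R\le2R^2 .
\end{equation}

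\subsection{Nonnegative Ricci curvature}
The next statements are due to Cheeger and Colding \cite{CC1,CC2,Colding}.

\begin{lemma}\label{lem:CC}
Let $(M_i^n,g_i,x_i)$ be complete, with $\Ric\ge0$ and $\Vol B(x_i,1)\ge\theta\omega_n$, and let $(X,o)$ be their pointed Gromov--Hausdorff limit. Let $\Theta_X(y,r)$ be the volume ratio of $X$ for the Hausdorff measure.
\begin{enumerate}
\item The volume measures converge, $\Theta_X(y,\cdot)$ is nonincreasing, and $\Theta_X(y,0^+)=1$ for almost every $y$.
\item If $\Theta_X(y,\cdot)$ is constant, then $X$ is a metric cone with vertex $y$.
\item If $X$ contains a line, then it splits as $\RR\times X'$ along this line. There are then harmonic functions $b_i$ on $B(x_i,1)$ with $\int_{B(x_i,1)}\big||\nabla b_i|^2-1\big|\to0$.
\end{enumerate}
\end{lemma}

By (1) and compactness, for every $\gamma>0$ a flow admissible at scale $r$ has the following property:
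\begin{equation}\label{eq:subball}
\text{each }B_t(x,r)\text{ contains a ball }B_t(z,\rho)\text{ with }\rho=c(\gamma)r\text{ and }\Theta(z,t,\rho)\ge1-\gamma .
\end{equation}

We use two more tools from \cite{CC1}, both valid on complete manifolds with $\Ric\ge0$. Every ball $B(x,r)$ supports a smooth \emph{good cutoff} $0\le\phi\le1$, equal to $1$ on $B(x,r/2)$, with $r|\nabla\phi|+r^2|\Delta\phi|\le C$. The \emph{segment inequality} states that, for $F\ge0$,
\[
\int_{B(x,r)\times B(x,r)}\Big(\int_{\gamma_{a,a'}}F\Big)\,dv(a)\,dv(a')\le Cr^{n+1}\int_{B(x,2r)}F\,dv,
\]
where $\gamma_{a,a'}$ is a minimizing geodesic from $a$ to $a'$.

\subsection{Pseudolocality and distance distortion}
Perelman's pseudolocality theorem \cite[Theorem 10.1]{Perelman} holds for complete flows of bounded curvature by \cite{CTY}. With the isoperimetric inequality of \cite{CM}, it takes the following form; compare \cite{TW}.

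\begin{theorem}\label{thm:pseudo}
For $\alpha\in(0,1]$ there is $\gamma=\gamma(n,\alpha)>0$ such that, on a Ricci flow with $\Ric\ge0$, the condition $\Theta(z,s,\rho)\ge1-\gamma$ implies
\[
|\Rm|\le\frac{\alpha}{t-s}\quad\text{on }B_t(z,\gamma\rho),\qquad0<t-s\le\gamma^2\rho^2 .
\]
\end{theorem}

Set $\gamma_1=\gamma(n,1)$. We also recall \cite[Lemma 8.3]{Perelman}. If $|\Rm|\le a^{-2}$ on $B_t(z,a)$, then $(\partial_t-\Delta)d_t(z,\cdot)\ge-C/a$ outside this ball, in the barrier sense. If the same bound also holds on $B_t(z',a)$, then
\begin{equation}\label{eq:hamilton}
\frac d{dt}d_t(z,z')\ge-\frac Ca .
\end{equation}
Suppose that $\Theta(z,s,\rho)\ge1-\gamma_1$ and $0<t-s\le\gamma_1^2\rho^2$. Taking $a=\sqrt{t-s}$, we find a dimensional constant $C_n$ such that
\begin{equation}\label{eq:D}
D:=d_t(z,\cdot)+C_n\sqrt{t-s}\quad\text{satisfies}\quad(\partial_t-\Delta)D\ge0\ \text{ where }D>(C_n+1)\sqrt{t-s}.
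\end{equation}

Let $\nu_{x,t;s}$ be the conjugate heat kernel measure at time $s$ based at $(x,t)$. The first estimate below is a variant of the shrinking balls lemma of \cite{ST}, in which curvature is controlled only near two well-chosen points.

\begin{lemma}\label{lem:distance}
There is $c_1\in(0,1/2]$ such that, on a flow admissible at scale $r_0$ and for $0<t-s\le c_1r_0^2$,
\[
d_s-C\sqrt{t-s}\le d_t\le d_s,\qquad\int_Md_s(x,\cdot)\,d\nu_{x,t;s}\le C\sqrt{t-s}.
\]
\end{lemma}
\begin{proof}
Put $\sigma=\sqrt{t-s}$. By \eqref{eq:subball}, any point $x$ has $g(s)$-distance at most $C\sigma$ from a point $z$ with $\Theta(z,s,\sigma/\gamma_1)\ge1-\gamma_1$. Choose such points $z,z'$ for $x,x'$. At time $t'\in(s,t]$, inequality \eqref{eq:hamilton} holds with $a=\sqrt{t'-s}$. Integration gives $d_t(z,z')\ge d_s(z,z')-C\sigma$, and the first estimate follows.

Next take a smooth nondecreasing function $f$, constant on $(-\infty,(C_n+2)\sigma]$, with $f''\le1/\sigma$ and $\lambda\le f(\lambda)\le\lambda+C\sigma$ for $\lambda\ge0$. By \eqref{eq:D}, the function $f(D)+(t'-s)/\sigma$ is a nonnegative supersolution of the heat equation for $t'\in[s,t]$. Hence
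\[
\int d_s(z,\cdot)\,d\nu_{x,t;s}\le f(D(x,t))+\sigma\le C\sigma .\qedhere
\]
\end{proof}

\subsection{An integral curvature bound}
Let $r_{\Rm}(x,t)$ be the supremum of all $r$ such that $|\Rm|\le r^{-2}$ on $P(x,t,r)$. Let $P^*(x,t;r)$ be the set of $(y,t')$ with $|t'-t|\le r^2$ for which $\nu_{x,t;t-r^2}$ and $\nu_{y,t';t-r^2}$ have $1$-Wasserstein distance less than $r$. Suppose that the flow is defined on $[t-2r^2,t+r^2]$ and that the pointed Nash entropy satisfies $\mathcal N_{x,t}(r^2)\ge-Y$. Bamler \cite[Theorem 2.28]{Bamler3} proved that then
\begin{equation}\label{eq:bamler}
\iint_{P^*(x,t;r)}r_{\Rm}^{-p}\,dv\,dt'\le C(n,Y,p)\,r^{n+2-p}\qquad(0<p<4).
\end{equation}
See the appendix of \cite{Bamler4} for noncompact flows of the kind considered here. We need \eqref{eq:bamler} on ordinary parabolic balls.

\begin{lemma}\label{lem:integral}
There is $C$ such that a flow on $[t-Cr^2,t+Cr^2]$, admissible at scale $Cr$, satisfies
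\[
\iint_{P(x,t,r)}r_{\Rm}^{-7/2}\,dv\,dt'\le Cr^{n-3/2}.
\]
\end{lemma}
\begin{proof}
Let $(y,t')\in P(x,t,r)$. By Lemma~\ref{lem:distance}, the measures $\nu_{x,t;s}$ and $\nu_{y,t';s}$ have Wasserstein distance less than $Ar$ at $s=t-r^2$, for some $A=A(n,\theta)\ge1$. This distance does not increase as $s$ decreases \cite{Bamler1}. Hence $P(x,t,r)\subset P^*(x,t;Ar)$.

Admissibility gives a uniform Sobolev inequality at scale $Ar$ on each slice. As $R\ge0$, it follows that $\mathcal N_{x,t}(A^2r^2)\ge\mu(g(t-A^2r^2),A^2r^2)\ge-C$. Now apply \eqref{eq:bamler}.
\end{proof}

\section{A barrier for the scalar curvature}\label{sec:barrier}
In this section $(M^n,g(t))$ is admissible at scale $r_0$. All radii called $r$ or $r'$ are at most $r_0$, and all times lie in the interval of existence.

We begin by spreading a lower bound for $R$ forward in time. The barrier is centered at an almost Euclidean point, and needs no curvature bound anywhere else.

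\begin{lemma}\label{lem:barrier}
Let $A\ge1$. If $R(\cdot,s)\ge m\ge0$ on $B_s(y,r)$, then
\[
R(\cdot,t)\ge c(A)\,m\quad\text{on }B_t(y,Ar),\qquad A^{-1}r^2\le t-s\le Ar^2 .
\]
\end{lemma}
\begin{proof}
Assume $r=1$ and $s=0$. Choose $B_0(z,\rho)\subset B_0(y,1)$ as in \eqref{eq:subball} with $\gamma=\gamma_1$, and let $D$ be as in \eqref{eq:D}. Fix $\tau_0\le\min\{A^{-1},\gamma_1^2\rho^2\}$ with $0<(C_n+1)\sqrt{\tau_0}<\rho/2$, and put $\Lambda=2(A+1)/\tau_0$.

Let $\varphi(\lambda)$ be a nonincreasing $C^2$ function that equals $1$ for $\lambda\le\rho/2$, is positive exactly for $\lambda<\rho$, and equals $(\rho-\lambda)_+^3$ for $\lambda$ near or beyond $\rho$. Then $\varphi''+\Lambda\varphi'+K\varphi\ge0$ for some $K=K(A)$. Define
\[
v=me^{-Kt}\varphi(D-\Lambda t),\qquad0\le t\le\tau_0 .
\]
The factor $\varphi(D-\Lambda t)$ equals $1$ near every point where \eqref{eq:D} does not apply. Therefore, in the barrier sense,
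\[
(\partial_t-\Delta)v\le-me^{-Kt}(K\varphi+\Lambda\varphi'+\varphi'')\le0 .
\]
The function $v$ has compact support, and $v\le R$ at $t=0$. By \eqref{eq:Rineq} and the maximum principle, $v\le R$. In particular $R\ge me^{-K\tau_0}$ on $B_t(y,A)$ for $\tau_0/2\le t\le\tau_0$. Restarting at time $\tau_0/2$ and repeating at most $2A/\tau_0$ times proves the lemma.
\end{proof}

Where $R$ is already bounded, the barrier gives a Harnack inequality.

\begin{lemma}\label{lem:harnack}
Suppose that $R\le r^{-2}$ on $P(y,t,r)$. Then
\[
R(y,t)\le C(A)\,R(y',t')\qquad\text{if }r^2\le t'-t\le Ar^2\text{ and }y'\in B_{t'}(y,Ar).
\]
\end{lemma}
\begin{proof}
Assume $r=1$ and $t=0$. Take a smooth domain $\Omega$ between $B_0(y,1/2)$ and $B_0(y,1)$. Let $w$ solve the heat equation on $\Omega\times[-1,1]$ with $w=R$ on the parabolic boundary. By \eqref{eq:Rineq}, $w\le R\le e^4w$.

Since $0\le\Ric\le g$ on this cylinder, the metrics there are uniformly equivalent. The local Li--Yau estimate for Ricci flow \cite{BCP} gives $|\nabla w|^2-2w\partial_tw\le Cw^2$ on $B_0(y,c)\times[0,1/2]$. Integrating it, we get $R(\cdot,1/2)\ge cR(y,0)$ on $B_{1/2}(y,c)$, with a smaller $c$. Lemma~\ref{lem:barrier} finishes the proof.
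\end{proof}

We measure the scalar curvature at scale $r$ by the scale-invariant quantity
\[
q(x,t,r)=r^2\inf_{B_{t+r^2}(x,r)}R(\cdot,t+r^2),
\]
which is continuous in $r$. Lemma~\ref{lem:barrier} gives
\begin{equation}\label{eq:qcompare}
q(y,t,r)\le C(A)\,r^2R(y',t')\qquad\text{if }2r^2\le t'-t\le Ar^2\text{ and }y'\in B_{t'}(y,Ar).
\end{equation}
Thus $q(x,t,r)\le Cq(x,t,r')$ for $2r\le r'\le4r$. By iteration there is $N=N(n,\theta)$ with
\begin{equation}\label{eq:polynomial}
q(x,t,r')\ge c\,(r/r')^Nq(x,t,r)\qquad\text{for }r'\ge2r .
\end{equation}

Conversely, a point of large curvature forces $q$ to have a definite size at some nearby point and small scale.

\begin{lemma}\label{lem:picking}
There is $q_1=q_1(n,\theta)>0$ with the following property. Suppose that $R(y,t)=Q\ge r_0^{-2}$ and that the flow is defined on $[t-2/Q,t+2/Q]$. Then there are $(y',t')$ and $r\le Q^{-1/2}$ such that
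\[
|t'-t|\le2/Q,\qquad d_{t+2/Q}(y,y')\le2Q^{-1/2},\qquad q(y',t',r)\ge q_1 .
\]
\end{lemma}
\begin{proof}
If $R>4Q$ at some point of $P(y,t,Q^{-1/2})$, move to that point and repeat with the new value of $R$. The displacements are bounded by geometric series, and the process stops because the curvature is bounded. At the last point $(y',t')$ we have $Q'=R(y',t')\ge Q$ and $R\le4Q'$ on $P(y',t',r)$, where $r=Q'^{-1/2}$. Apply Lemma~\ref{lem:harnack} with radius $r/2$ and $A=4$.
\end{proof}

\section{The Bianchi identity and a Liouville theorem}\label{sec:liouville}
This section concerns nonnegative solutions of the linearization of \eqref{eq:identities}. The first step is a removable singularity theorem in Euclidean space. Its proof tests the Bianchi identity against a radial vector field, in the manner of Pohozaev.

\begin{lemma}\label{lem:flat}
Write $\RR^n=\RR^k\times\RR^d$ with coordinates $(\xi,\eta)$, where $d\ge3$. Let $H$ be a smooth field of nonnegative symmetric matrices on $\{\eta\ne0\}\times\RR$ satisfying
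\[
\partial_tH=\Delta H,\qquad\dv H=\tfrac12d\tr H .
\]
Then $H$ extends to a smooth solution on $\RR^n\times\RR$.
\end{lemma}
\begin{proof}
The set $\{\eta=0\}\times\RR$ is polar for the heat equation, since the supersolution $|\eta|^{2-d}$ is infinite on it. For a constant vector $e$, the nonnegative solution $H(e,e)$ therefore extends across it as a locally integrable supersolution \cite[Chapter 7]{Watson}. Hence
\[
\mathcal B=(\partial_t-\Delta)H
\]
is a Radon measure supported on $\{\eta=0\}$, with values in the nonnegative symmetric matrices.

Let $\chi(\xi,t)\ge0$ and $\phi(\eta)$ be smooth and compactly supported, with $\phi=1$ near $0$. Put
\[
V=\chi\phi\,\eta,\qquad W=(\partial_t+\Delta)V,\qquad G=H-\tfrac12(\tr H)I .
\]
Then $\dv G=0$ on $\{\eta\ne0\}$, and $W=O(|\eta|)$. Let $\zeta_r(\eta)$ vanish for $|\eta|\le r$, equal $1$ for $|\eta|\ge2r$, and satisfy $|\nabla\zeta_r|\le2/r$. The tensors $\nabla(\zeta_rW)$ are uniformly bounded. By dominated convergence,
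\[
0=\lim_{r\to0}\iint\langle G,\nabla(\zeta_rW)\rangle=\iint\langle G,(\partial_t+\Delta)\nabla V\rangle .
\]
On $\{\eta=0\}$, the tensor $\nabla V$ is $\chi$ times the projection onto $\RR^d$. So the last identity reads
\[
\frac d2\int\chi\,d(\tr\mathcal B)=\int\chi\,d(\tr_{\RR^d}\mathcal B)\le\int\chi\,d(\tr\mathcal B).
\]
Since $d\ge3$, we get $\tr\mathcal B=0$, and hence $\mathcal B=0$.
\end{proof}

Averaging over the cross-section transfers this to singular cones. Let $X=\RR^k\times C(Z)$ be a limit space as in Lemma~\ref{lem:CC}, where $C(Z)$ is a metric cone. Let $\xi$ be the projection to $\RR^k$, let $\rho$ be the radial coordinate of $C(Z)$, and put $\Sigma=\{\rho=0\}$. We assume:
\begin{itemize}
\item[(a)] $d=n-k\ge3$, and $X$ is a smooth Ricci-flat manifold on an open set $\Reg\subset X\setminus\Sigma$ of full measure, invariant under translations and dilations.
\item[(b)] For each compact $K\subset X\setminus\Sigma$ there are $\chi_j\in W^{2,2}_{\rm loc}(\Reg)$, vanishing near $K\setminus\Reg$, with $\int_K\big(|1-\chi_j|+|\nabla\chi_j|+|\Delta\chi_j|\big)\to0$.
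\end{itemize}

\begin{proposition}\label{prop:liouville}
Assume \textup{(a)} and \textup{(b)}. Let $h\ge0$ be a smooth symmetric $2$-tensor on $\Reg\times\RR$, put $u=\tr h$, and suppose that
\[
\partial_th=\Delta_Lh,\qquad\dv h=\tfrac12du .
\]
Suppose also that $u$ is bounded on compact subsets of $(X\setminus\Sigma)\times\RR$, and that
\begin{equation}\label{eq:decay}
\sup\{u(y,A^2):y\in\Reg,\ \xi(y)=0,\ \rho(y)=A\}\to0\qquad\text{as }A\to\infty .
\end{equation}
Then $h\equiv0$.
\end{proposition}
\begin{proof}
On $\RR^k\times\RR^d$ put $\rho=|\eta|$. On either space let $g_\perp$ be the metric of the second factor. The $O(d)$-invariant symmetric $2$-tensors and vector fields on $\{\eta\ne0\}$ have the form
\[
\kappa=a\,d\rho^2+b\,g_\perp+\sum_ja_j\,d\xi^jd\rho+\sum_{j,l}a_{jl}\,d\xi^jd\xi^l,\qquad V=\psi\nabla\rho+\sum_j\psi_j\nabla\xi^j,
\]
with coefficients depending on $(\xi,\rho,t)$. The same formulas define $\kappa_X$ and $V_X$ on $\Reg$.

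On both spaces, $d\xi^j$ and $g_\perp$ are parallel and $\nabla^2\rho=(g_\perp-d\rho^2)/\rho$. Moreover, $\Ric=0$ and the curvature tensor annihilates $\nabla\rho$ and $\nabla\xi^j$. So the curvature term in $\Delta_L\kappa_X$ vanishes, and
\begin{equation}\label{eq:transfer}
\Delta_L(\kappa_X)=(\Delta\kappa)_X,\qquad\operatorname{Sym}\nabla(V_X)=(\operatorname{Sym}\nabla V)_X .
\end{equation}

Define an $O(d)$-invariant tensor $H$ on $\{\eta\ne0\}\times\RR$ by requiring that $\langle H,\kappa\rangle$ be the average of $\langle h,\kappa_X\rangle$ over $Z$, for each $(\xi,\rho,t)$ and each invariant $\kappa$. Since $\kappa\ge0$ implies $\kappa_X\ge0$, we have $H\ge0$. The function $U=\tr H$ is the average of $u$.

Take $\kappa$ and $V$ with compact support in $\{\rho>0\}\times\RR$, and test the equations for $h$ against $\chi_j\kappa_X$ and $\chi_jV_X$. As $|h|\le u$ is bounded on the supports, (b) lets us pass to the limit. By \eqref{eq:transfer},
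\[
\iint\langle H,(\partial_t+\Delta)\kappa\rangle=0,\qquad\iint\langle H-\tfrac12UI,\nabla V\rangle=0 .
\]
Averaging over $O(d)$ extends these identities to all test fields supported in $\{\eta\ne0\}$. Thus $H$ satisfies the hypotheses of Lemma~\ref{lem:flat}, and $U$ is a nonnegative solution of the heat equation on all of $\RR^n\times\RR$.

For such a solution, the classical Harnack inequality gives
\[
U(p,t)\le U(p',t')\exp\frac{|p-p'|^2}{4(t'-t)}\qquad(t<t').
\]
Choose $t'=A^2$ and $p'=(0,\eta)$ with $|\eta|=A$, and let $A\to\infty$. By \eqref{eq:decay}, $U\equiv0$, so $h\equiv0$.
\end{proof}

\section{The critical density and the Harnack inequality}\label{sec:critical}
Call a sequence of pointed flows $(M_i,g_i(t),x_i)$ with scales $L_i\to\infty$ \emph{bad of density $\vartheta$} if $g_i$ is defined on $[-L_i^2,L_i^2]$, is admissible at scale $L_i$, and satisfies
\[
q(x_i,0,1)\ge q_1,\qquad q(x_i,0,L_i)\to0,\qquad\Theta(x_i,0,L_i)\to\vartheta .
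\]
Here $q_1$ is the constant of Lemma~\ref{lem:picking}. Theorem~\ref{thm:harnack} will follow quickly from the next statement.

\begin{proposition}\label{prop:nobad}
There are no bad sequences.
\end{proposition}

Suppose that there is one. The densities of bad sequences form a subset of $[\theta,1]$, which is closed by a diagonal argument. Let $\vartheta_*$ be its maximum, and fix a bad sequence of density $\vartheta_*$.

\subsection{The choice of scale}
Put $\delta_i=q(x_i,0,L_i)^{1/2}$, which is positive by \eqref{eq:polynomial}. For large $i$ we have $q(x_i,0,1)>\delta_i$ and $q(x_i,0,L_i/2)\le C\delta_i^2<\delta_i$. Let $r_i$ be the largest $r\in[1,L_i/2]$ with $q(x_i,0,r)=\delta_i$. Two applications of \eqref{eq:polynomial} give, for large $i$,
\[
\delta_i^2\ge c(r_i/L_i)^N\delta_i,\qquad\delta_i\ge q(x_i,0,2r_i)\ge cr_i^{-N}q_1 .
\]
Hence $L_i/r_i\to\infty$ and $r_i\to\infty$.

For fixed $s>0$ we also have $q(x_i,0,sr_i)\le C(s)\delta_i\to0$. Replacing $L_i$ by $sr_i$ therefore gives a bad sequence along any subsequence on which $\Theta(x_i,0,sr_i)$ converges. Its density is at most $\vartheta_*$ by maximality, and at least $\vartheta_*$ by the Bishop--Gromov inequality. So $\Theta(x_i,0,sr_i)\to\vartheta_*$.

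From now on we rescale the flows so that $r_i$ becomes $1$. Their time intervals exhaust $\RR$, and their admissible scales tend to infinity. For each $A\ge1$ and all large $i$,
\begin{equation}\label{eq:normalized}
q(x_i,0,1)=\delta_i,\qquad q(x_i,0,A)\le\delta_i,\qquad q(x_i,0,r_i^{-1})\ge q_1 .
\end{equation}

By Lemma~\ref{lem:CC}, a subsequence of $(M_i,g_i(0),x_i)$ converges to a metric cone $(X,o)$ with $\Theta_X(o,\cdot)\equiv\vartheta_*$. Write $X=\RR^k\times C(Z)$ with $k$ maximal, and define $\xi,\rho,\Sigma$ as in Section~\ref{sec:liouville}. Then
\begin{equation}\label{eq:offspine}
\Theta_X(y,0^+)>\vartheta_*\qquad\text{for }y\notin\Sigma .
\end{equation}
Indeed, $\Theta_X(y,r)$ decreases to $\vartheta_*$ as $r\to\infty$. If it is constant and $y\ne o$, then $y$ is a second vertex. The segment from $o$ to $y$ then extends to a line, which splits off, and so $y\in\Sigma$.

Let $\mathcal Q_A=B_0(x_i,A)\times[-A,A]$. By \eqref{eq:normalized}, there is a point of $B_{t'}(x_i,A+2)$ at time $t'=(A+2)^2$ where $R\le\delta_i$. We compare with this point using \eqref{eq:qcompare} and Lemma~\ref{lem:harnack}. For $(y,t)\in\mathcal Q_A$ and $0<s\le1$ we obtain
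\begin{gather}
q(y,t,s)\le C(A,s)\delta_i,\label{eq:qsmall}\\
R(y,t)\le C(A,s)\delta_i\qquad\text{if }R\le s^{-2}\text{ on }P(y,t,s).\label{eq:Rsmall}
\end{gather}

\subsection{The limit is a static Ricci-flat cone}
We first check that all time slices converge to $X$.

\begin{lemma}\label{lem:static}
For each $A$, we have $|d_t-d_0|\to0$ uniformly on $B_0(x_i,A)$ and for $|t|\le A$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:distance}, the distances $d_t$ with $|t|\le A$ differ by at most $C(A)$. In particular $\mathcal Q_A$ has bounded volume. On $\mathcal Q_A\cap\{r_{\Rm}\ge s\}$, we have $R\to0$ uniformly by \eqref{eq:Rsmall}. On the rest of $\mathcal Q_A$, we have $R\le Cs^{3/2}r_{\Rm}^{-7/2}$. As $s$ is arbitrary, Lemma~\ref{lem:integral} gives
\begin{equation}\label{eq:L1}
\iint_{\mathcal Q_A}R\,dv\,dt\to0\qquad\text{for every }A .
\end{equation}

Let $-A\le t_1<t_2\le A$, let $y,y'\in B_0(x_i,A)$, and fix $s\in(0,1)$. Put $E=B_{t_1}(y,s)$ and $E'=B_{t_1}(y',s)$. By \eqref{eq:L1}, both sets have $g_i(t_2)$-volume at least $cs^n$ for large $i$. The rate of decrease of $d_t(a,a')$ is at most the integral of $R$ along a minimizing geodesic, and $dv_{t_2}\le dv_t$ for $t\le t_2$. The segment inequality at each time and \eqref{eq:L1} therefore give
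\[
\int_{E\times E'}(d_{t_1}-d_{t_2})\,dv_{t_2}\,dv_{t_2}\to0 .
\]
So some pair in $E\times E'$ has $d_{t_1}-d_{t_2}=o(1)$. It follows that $0\le d_{t_1}(y,y')-d_{t_2}(y,y')\le4s+o(1)$, uniformly in the points and times.
\end{proof}

Consequently $\Theta(y_i,t_i,s)\to\Theta_X(y,s)$ whenever $y_i\to y$ and $t_i$ is bounded. Put
\[
\Reg=\{y\in X:\Theta_X(y,0^+)>1-\gamma_1\},\qquad\Sing=X\setminus\Reg .
\]

\begin{lemma}\label{lem:regular}
After passing to a subsequence, the flows converge smoothly on $\Reg\times\RR$ to a static Ricci-flat metric. Conditions \textup{(a)} and \textup{(b)} of Section~\ref{sec:liouville} hold.
\end{lemma}
\begin{proof}
The set $\Reg$ is open, has full measure, and is invariant under translations and dilations. Let $y_i\to y\in\Reg$, and choose $s$ with $\Theta_X(y,s)>1-\gamma_1$. Theorem~\ref{thm:pseudo}, started at time $t-\gamma_1^2s^2$, bounds the curvature on $B_t(y_i,\gamma_1s)$ for large $i$, uniformly for bounded $t$. Shi's estimates give smooth convergence. By \eqref{eq:Rsmall} the limit is Ricci flat, and hence static.

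If $o\in\Reg$, this curvature bound gives $q(x_i,0,r_i^{-1})\to0$, contrary to \eqref{eq:normalized}. Therefore $\Sigma\subset\Sing$.

If $y_i\to y$ and $t_i\in[0,1]$, then $\limsup r_{\Rm}(y_i,t_i)\le d(y,\Sing)$. Otherwise the curvature would be bounded near a point of $\Sing$, which would then have density one. By Lemma~\ref{lem:integral} and volume convergence,
\begin{equation}\label{eq:minkowski}
\Vol\big(B(o,A)\cap\{d(\cdot,\Sing)<r\}\big)\le C(A)r^{7/2}.
\end{equation}
The $r$-neighborhood of $\Sigma$ in $B(o,1)$ has volume comparable to $r^d$, so $d\ge4$. This proves (a).

For (b), take a maximal $r$-separated set $\{p_l\}$ in $K\cap\Sing$. Let $\phi_l$ be a limit of good cutoffs for balls converging to $B(p_l,4r)$. By elliptic estimates, $\phi_l\in W^{2,2}_{\rm loc}(\Reg)$, and $r|\nabla\phi_l|+r^2|\Delta\phi_l|\le C$ there. The balls have bounded overlap, so $\chi_r=\prod_l(1-\phi_l)$ obeys the same bounds. It vanishes near $K\cap\Sing$, and equals $1$ outside the $4r$-neighborhood of $\Sing$. By \eqref{eq:minkowski}, the integral in (b) is $O(r^{3/2})$.
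\end{proof}

\subsection{The normalized Ricci tensor}
The maximality of $\vartheta_*$ controls $R$ at all points away from $\Sigma$, including singular ones.

\begin{lemma}\label{lem:offspine}
If $y_i\to y\in X\setminus\Sigma$ and $t_i$ is bounded, then $R(y_i,t_i)/\delta_i$ is bounded. If $\xi(y)=0$ and $\rho(y)=A\ge1$, then
\begin{equation}\label{eq:quadratic}
\limsup_{i\to\infty}\frac{R(y_i,A^2)}{\delta_i}\le\frac{C}{A^2},
\end{equation}
with $C$ independent of $y$ and $A$.
\end{lemma}
\begin{proof}
Suppose first that $R(y_i,t_i)\to\infty$ along a subsequence. By Lemmas~\ref{lem:picking} and~\ref{lem:static}, there are $y_i'\to y$, bounded times $t_i'$ and radii $s_i\to0$ with $q(y_i',t_i',s_i)\ge q_1$. Using \eqref{eq:offspine}, fix $s\in(0,1]$ with $\Theta_X(y,s)>\vartheta_*$. By \eqref{eq:qsmall}, $q(y_i',t_i',s)\to0$. Recenter at $(y_i',t_i')$ and rescale so that $s_i$ becomes $1$. With scales $s/s_i$, this is a bad sequence of density $\Theta_X(y,s)>\vartheta_*$, which is impossible.

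Thus $R$ is uniformly bounded near compact subsets of $(X\setminus\Sigma)\times\RR$, and the first assertion follows from \eqref{eq:Rsmall}. In particular $R\to0$ uniformly near such sets.

For the second assertion, we now know that $R\le(A/2)^{-2}$ on $P(y_i,A^2,A/2)$ for large $i$. Lemma~\ref{lem:harnack}, with radius $A/2$ and $t'=4A^2$, gives
\[
R(y_i,A^2)\le CA^{-2}q(x_i,0,2A)\le CA^{-2}\delta_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nobad}]
The tensors $h_i=\Ric_{g_i}/\delta_i$ are nonnegative and satisfy the first two equations in \eqref{eq:identities}. They are locally uniformly bounded on $\Reg\times\RR$ by Lemma~\ref{lem:offspine}. By Lemma~\ref{lem:regular} and linear parabolic estimates, a subsequence converges smoothly to a tensor $h$.

By Lemma~\ref{lem:offspine}, $h$ satisfies the hypotheses of Proposition~\ref{prop:liouville}, so $h\equiv0$. But $q(x_i,0,1)=\delta_i$ gives $\tr h(\cdot,1)\ge1$ on $\Reg\cap B(o,1)$. This is a contradiction.
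\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Assume $r=1$, so that $m=q(x,0,1)$. We claim that there are $q_0,C_0$ such that $m\le q_0$ implies
\[
R\le C_0\qquad\text{on }B_1(x,2)\times[-1/2,1/2].
\]
If not, there are flows with $q(x_i,0,1)\to0$ and points of these cylinders at which $R\to\infty$. Lemma~\ref{lem:picking} gives $y_i\in B_1(x_i,3)$, $|t_i|\le3/4$ and $s_i\to0$ with $q(y_i,t_i,s_i)\ge q_1$. By \eqref{eq:qcompare},
\[
q(y_i,t_i,1/4)\le Cq(x_i,0,1)\to0 .
\]
After recentering and rescaling, a subsequence is bad. This contradicts Proposition~\ref{prop:nobad} and proves the claim.

Lemma~\ref{lem:harnack} now applies at each point of $B_0(x,1)\times[-1/4,1/4]$, with radius $\min\{1/2,C_0^{-1/2}\}$ and $t'=1$. It gives $R\le Cm$ there.
\end{proof}

\section{Ricci pinching and compactness}\label{sec:pinching}
All flows in this section are $\varepsilon$-pinched, and constants may also depend on $\varepsilon$.

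\subsection{Cones and lines}
Two geometric situations provide the smallness required by Theorem~\ref{thm:harnack}. In the first, an almost conical time slice controls the past.

\begin{lemma}\label{lem:cone}
Let $(M_i,g_i(t),x_i)$ be $\varepsilon$-pinched flows on $[-L_i^2,0]$, admissible at scales $L_i\to\infty$. Suppose that $\Theta(x_i,0,1)-\Theta(x_i,0,2)\to0$. Then, for every $A\ge1$,
\[
R\to0\quad\text{uniformly on }B_0(x_i,A)\times[-A,-A^{-1}].
\]
\end{lemma}
\begin{proof}
Let $m_i=\inf_{B_0(x_i,2)}R(\cdot,0)$. Suppose that $m_i\ge m>0$ along a subsequence. Then $\Ric\ge\varepsilon m\,g$ on these balls, and volume comparison with a round sphere gives $\Theta(x_i,0,2)\le(1-c(m))\Theta(x_i,0,1)$. This contradicts the hypothesis, so $m_i\to0$.

For $(y,t)$ in the stated region, \eqref{eq:qcompare} gives $q(y,t,\frac12A^{-1/2})\le C(A)m_i$. Apply Theorem~\ref{thm:harnack}.
\end{proof}

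In the second situation, an almost split time slice controls the future. The reason is that the flow hardly shortens a geodesic whose endpoints lie in large, almost Euclidean balls.

\begin{lemma}\label{lem:line}
Let $(M_i,g_i(t),x_i)$ be $\varepsilon$-pinched flows on $[0,1]$, admissible at scales $L_i\to\infty$. If $(M_i,g_i(0),x_i)$ converges to a space $(X,o)$ containing a line, then $q(x_i,0,1)\to0$.
\end{lemma}
\begin{proof}
Write $X=\RR\times X'$ and $o=(0,o')$. Fix $\alpha\in(0,1]$, and put $\gamma=\gamma(n,\alpha)$ and $s=\alpha^{-1/2}/\gamma$. By \eqref{eq:subball} and volume convergence, there is $z\in X'$ such that $\Theta_X((\lambda,z),s)>1-\gamma$ for one, and hence every, $\lambda\in\RR$. Let $\beta=d(o',z)$. Given $L$, choose $p_i^\pm\to(\pm L,z)$.

For large $i$, Theorem~\ref{thm:pseudo} gives $|\Rm|\le\alpha/t$ on $B_t(p_i^\pm,\alpha^{-1/2})$ for $0<t\le1$. Integrate \eqref{eq:hamilton} with $a=\sqrt{t/\alpha}$, and use $d_1\le d_0$. This gives
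\[
d_1(p_i^+,p_i^-)\ge2L-C\sqrt\alpha-o(1),\qquad d_1(x_i,p_i^\pm)\le\sqrt{L^2+\beta^2}+o(1).
\]
Let $i\to\infty$, then $L\to\infty$, then $\alpha\to0$. We see that every subsequential limit of $(M_i,g_i(1),x_i)$ contains a line.

Pass to such a subsequence and work at time $1$. Let $b_i$ be as in Lemma~\ref{lem:CC}(3), and let $\phi_i$ be a good cutoff for $B_1(x_i,1)$. By pinching and the Bochner formula,
\[
\varepsilon\int\phi_iR|\nabla b_i|^2\le\int\phi_i\Ric(\nabla b_i,\nabla b_i)\le\frac12\int(|\nabla b_i|^2-1)\Delta\phi_i\to0 .
\]
Since $\int\phi_i|\nabla b_i|^2\ge c$, the infimum of $R(\cdot,1)$ over the ball tends to zero.
\end{proof}

\subsection{The curvature estimate}
We first bound $R$ at a time that has both a past and a future.

\begin{proposition}\label{prop:interior}
An $\varepsilon$-pinched flow on $[-1,1]$ that is admissible at scale $1$ satisfies $R(\cdot,0)\le\Lambda$, where $\Lambda=\Lambda(n,\varepsilon,\theta)$.
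\end{proposition}
\begin{proof}
Suppose that $Q_i=R(x_i,0)\to\infty$ for a sequence of such flows. The function $\Theta(x_i,0,\cdot)$ is monotone on $(0,1]$ with values in $[\theta,1]$. So there are $r_i\to0$ with $r_i^2Q_i\to\infty$ and
\[
\Theta(x_i,0,r_i/A)-\Theta(x_i,0,Ar_i)\to0\qquad\text{for every }A .
\]
Rescale so that $r_i$ becomes $1$. Then $R(x_i,0)\to\infty$, and a subsequence of the time-zero slices converges to a cone $(X,o)$.

Let $y_i\to y$ with $d(o,y)=1$. Since $y$ is an interior point of a ray, every tangent cone at $y$ contains a line. By Lemma~\ref{lem:line} and a diagonal argument, there is $s=s(y)>0$ with $q(y_i,0,s)\le q_0$ for all large $i$. Theorem~\ref{thm:harnack} gives $R\le Cs^{-2}$ on $B_0(y_i,s)\times[-s^2/4,0]$.

The unit sphere of $X$ is compact. Hence there are $K,T>0$, independent of $i$, such that $R\le K$ on $\partial B_0(x_i,1)\times[-T,0]$ for large $i$. We may take $T\le1/(4K)$. By Lemma~\ref{lem:cone}, also $R(\cdot,-T)\le K$ on $B_0(x_i,1)$ for large $i$. The maximum principle for \eqref{eq:Rineq} now gives $R(x_i,0)\le K/(1-2KT)\le2K$, a contradiction.
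\end{proof}

To reach the final time, we trace large curvature backward until it meets a region covered by Lemma~\ref{lem:cone}.

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
After rescaling by $\min\{\sqrt t,r_0\}$, it suffices to bound $R(\cdot,0)$ for a flow on $[-1,0]$ that is admissible at scale $1$. Proposition~\ref{prop:interior} gives
\begin{equation}\label{eq:typeone}
\tau R(\cdot,-\tau)\le\Lambda\qquad(0<\tau\le1/2).
\end{equation}
Put $\alpha=4^{-\Lambda-1}$. We claim that there are $K\ge2$ and $A$ with the following property. If $K\tau\le c_1$ and $\tau R(x,-\tau)\ge\alpha$, then there are $y$ and $\sigma$ with
\begin{equation}\label{eq:ancestor}
2\tau\le\sigma\le K\tau,\qquad d_{-\sigma}(x,y)\le A\sqrt\sigma,\qquad\sigma R(y,-\sigma)\ge\alpha .
\end{equation}

To see this, let $m(\sigma)=\int R\,d\nu_{x,-\tau;-\sigma}$. By \eqref{eq:Rineq}, $-m'\le2\int R^2\,d\nu$. Together with \eqref{eq:typeone}, this gives $R(x,-\tau)=m(\tau)\le4^\Lambda m(2\tau)$. By Lemma~\ref{lem:distance}, the set $\{d_{-\sigma}(x,\cdot)>A\sqrt\sigma\}$ has $\nu$-measure at most $C/A$. If no pair satisfies \eqref{eq:ancestor}, then $-m'\le2(\alpha^2+C\Lambda^2/A)\sigma^{-2}$ on $[2\tau,K\tau]$. Since $m(K\tau)\le\Lambda/(K\tau)$, integration yields
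\[
\alpha\le4^\Lambda\left(\frac\Lambda K+\alpha^2+\frac{C\Lambda^2}A\right).
\]
As $4^\Lambda\alpha^2=\alpha/4$, this fails for large $K$ and $A$. The claim follows.

We next show that there is $\tau_1=\tau_1(n,\varepsilon,\theta)\in(0,1)$ with $\tau_1R(\cdot,-\tau_1)\le\alpha$. Otherwise there are flows with $\tau_iR(x_i,-\tau_i)\ge\alpha$ and $\tau_i\to0$. Choose $r_i\to0$ with $r_i^2/\tau_i\to\infty$ and $\Theta(x_i,0,r_i)-\Theta(x_i,0,2r_i)\to0$. Iterate \eqref{eq:ancestor}, and sum the distances in the smallest metric $d_0$. This produces $y_i$ and $\sigma_i\in[r_i^2,Kr_i^2]$ with
\[
d_0(x_i,y_i)\le4A\sqrt{\sigma_i},\qquad\sigma_iR(y_i,-\sigma_i)\ge\alpha .
\]
After rescaling by $r_i$, this contradicts Lemma~\ref{lem:cone}.

Finally, $R(\cdot,-\tau_1)\le1/(4\tau_1)$ on $M$. The maximum principle for \eqref{eq:Rineq} gives $R(\cdot,0)\le1/(2\tau_1)$.
\end{proof}

\subsection{Volume growth and the compactness theorem}
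It remains to derive admissibility from the entropy bound. Perelman's argument for this needs an upper bound for $R$. Under pinching, the gradient of a cutoff function can serve as the test function instead.

\begin{lemma}\label{lem:volume}
Let $(M^n,g)$ be complete and $\varepsilon$-pinched. If $\mu(g,r^2)\ge-Y$ and $10r\le\diam(M,g)\le\infty$, then $\Vol B(x,r)\ge c(n,\varepsilon,Y)r^n$ for every $x$.
\end{lemma}
\begin{proof}
Assume $r=1$. Put $V=\Vol B(x,1)$, and let $\phi$ be a good cutoff for this ball. The constants in this proof depend only on $n$ and $\varepsilon$. There is a point at distance $3$ from $x$, and $\phi$ vanishes on the unit ball around it. Volume doubling and the Poincar\'e inequality on $B(x,4)$ give $\int|\nabla\phi|^2\ge cV$. By pinching and the integrated Bochner formula,
\[
\int\left(|\nabla^2\phi|^2+\varepsilon R|\nabla\phi|^2\right)\le\int(\Delta\phi)^2\le CV .
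\]
So the Lipschitz function $w=|\nabla\phi|/\|\nabla\phi\|_{L^2}$ satisfies $\int(4|\nabla w|^2+Rw^2)\le C$. Jensen's inequality gives $-\int w^2\log w^2\le\log V$. Hence $-Y\le C+\log V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $M$ is noncompact. By Lemma~\ref{lem:volume}, the flow is admissible at every scale, with one constant $\theta$. Theorem~\ref{thm:estimate} on $[t-r^2,t]$ gives $R(\cdot,t)\le Cr^{-2}$ for all $r$. Therefore $R\equiv0$, and $\Ric\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Here constants may depend on $g(0)$. Since $R>0$, the time $T$ is finite, and it is enough to consider $t$ close to $T$. The diameter $\ell(t)$ is nonincreasing. By Perelman's monotonicity, $\mu(g(t),\tau)\ge-Y$ for some $Y$, all $t$ and all $\tau\le T+\ell(0)^2$. By Lemma~\ref{lem:volume}, the flow on $[0,t]$ is admissible at scale $\ell(t)/10$, with $\theta$ independent of $t$. Theorem~\ref{thm:estimate} then gives $R(\cdot,t)\le C\ell(t)^{-2}$.

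The Ricci curvature is unbounded on $[0,T)$ by \cite{Sesum}, and hence so is $R$. From \eqref{eq:Rineq} we get
\begin{equation}\label{eq:Rmax}
\max_MR(\cdot,t)\ge\frac1{2(T-t)} .
\end{equation}
It follows that $\ell(t)^2\le C(T-t)$.

The lowest eigenvalue of $-4\Delta+R$ is at most $n/(2(T-t))$ by \cite[\S\S1--2]{Perelman}. Testing $\mu(g(t),T-t)$ with its eigenfunction gives $\Vol_t(M)\ge c(T-t)^{n/2}$. Since $\Vol_t(M)\le\omega_n\ell(t)^n$, we obtain $\ell(t)^2\ge c(T-t)$, and so $R\le C/(T-t)$.

For the lower bound, apply Lemma~\ref{lem:harnack} at a maximum point of $R(\cdot,2t-T)$, with radius $c\sqrt{T-t}$. By \eqref{eq:Rmax} and the diameter bound, $R(\cdot,t)\ge c/(T-t)$ on all of $M$.
\end{proof}

\end{document}
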